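# Local Perfect Sampling of Ising Models up to the Critical Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we ask how much of a dependent system must be examined to sample a few of its coordinates exactly. For ferromagnetic Ising models on graphs of bounded degree, we show that bounded susceptibility suffices: any $k$ spins of one consistent, exact sample can be produced in expected time $O(k)$, with exponential tails and with no assumption on the growth of the graph. This covers the whole tree uniqueness regime on every graph, and the whole high temperature phase on every transitive graph. On Cayley graphs the condition is also necessary for the free state. The proof uses conditional mean centering to show that the backward histories of Glauber dynamics are subcritical.

## 1. Introduction

Many applications need only a few coordinates of a sample from a very large dependent system. One would like to produce them exactly, at a cost that does not depend on the size of the system. In ergodic theory this is the question of finitary codings, and in computer science that of local samplers.

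For the Ising model on $\mathbb Z^d$, it is possible at all temperatures above the critical one (van den Berg and Steif, 1999). Anand and Jerrum (2022) treat graphs of subexponential growth under strong spatial mixing. These arguments balance an exponentially small probability of looking far against the volume of a ball, and they fail when balls grow exponentially. On such graphs finitary codings exist (Harel and Spinka, 2022), but a bound on the coding radius says little about the cost.

The local samplers that we know of for arbitrary graphs of maximum degree $\Delta$ need weak interactions. See Feng et al. (2023), Liu et al. (2025), and the information percolation analysis of Lubetzky and Sly (2017). For instance, the recent work of Feng, Yang, Yu and Zhang (2026) requires $e^{2\beta}<1+1/(2\Delta-1)$, where $\beta$ is the inverse temperature. Global sampling is fast up to the tree uniqueness threshold $e^{2\beta}=1+2/(\Delta-2)$ (Mossel and Sly, 2013). Our goal is to close this gap for ferromagnets, and to go past it, to the critical point of each individual graph.

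Let $V$ be a set of $n$ sites. The Ising model is
$$
\mathbb P_{Q,\mu}(X=x)=\frac1{Z(Q,\mu)}\exp\Big(\frac12x^\top Qx+\mu^\top x\Big),\qquad x\in\{\pm1\}^V, \tag{1}
$$
where $Q$ is symmetric, with zero diagonal and nonnegative entries. Sites $i,j$ are neighbors, written $i\sim j$, if $Q_{ij}>0$. The susceptibility is
$$
\chi(Q)=\max_i\sum_j\mathbb E_{Q,0}(X_iX_j).
$$
If $V$ is countably infinite, (1) is replaced by a Gibbs measure, and $\chi(Q)$ by its supremum over finite principal submatrices.

Attach i.i.d. labels to the sites. A *local sampler* gives, for each site $v$, a procedure that inspects labels adaptively, halts almost surely and returns a spin $Y_v$. The vector $(Y_v)_{v\in V}$ must have exactly the law (1). Answers to different queries are thus consistent, whatever their order. We write $R(v)$ for the set of sites whose labels are inspected. Our results are as follows.

- On every transitive graph and at every temperature above the critical one, there is an equivariant local sampler for which $|R(v)|$ has exponential tails. As a consequence, local expectations are analytic there.
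- On Cayley graphs, at or below the critical temperature, no equivariant local sampler of the free state has $\mathbb E|R(v)|<\infty$.
- For every model of bounded degree, bounded parameters and bounded susceptibility, Glauber dynamics has subcritical backward histories. This yields a local sampler with constant expected time per spin.

The starting point is an idea of Mukherjee, Mukherjee and Yuan (2018). To detect a sparse external field, they center each spin by its conditional mean given the others. A positive field then produces a drift of one sign, whatever the dependence. We apply this observation to the generator of Glauber dynamics. We also use two other devices from their proofs, monotone likelihood ratios and the Gaussian transform.

Section 2 treats transitive graphs and Section 3 general models. Section 4 contains some discussion. The main proofs are in Section 5, and three auxiliary lemmas are proved in the Appendix.

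## 2. Local Sampling on Transitive Graphs

Let $G$ be an infinite, connected, locally finite, vertex-transitive graph. Take $Q$ to be $\beta>0$ times its adjacency matrix, and $\mu=h\mathbf 1$. Let $\beta_c$ be the critical inverse temperature. Then $\chi(Q)<\infty$ if and only if $\beta<\beta_c$ (Aizenman, Barsky and Fernández, 1987; Duminil-Copin and Tassion, 2016). A sampler is *equivariant* if its output and its inspected sets commute with the automorphisms of $G$.

### 2.1. High temperature states

**Theorem 1.** *If $\beta<\beta_c$ and $h\in\mathbb R$, the unique Gibbs measure has an equivariant local sampler with $\mathbb P(|R(v)|>k)\le Ce^{-ck}$ for all $k$, for some $c,C>0$.*

The bound concerns the number of labels inspected, and the graph may be nonamenable. It has the following consequence, which Ott (2020) proved on $\mathbb Z^d$, also by way of backward histories.

**Theorem 2.** *If $f$ depends on finitely many spins, then $(\beta,h)\mapsto\mathbb E_{\beta,h}f$ is real analytic on $(0,\beta_c)\times\mathbb R$.*

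### 2.2. Critical and low temperature states

The range in Theorem 1 cannot be enlarged.

**Theorem 3.** *Let $G$ be a Cayley graph, $h=0$ and $\beta\ge\beta_c$. Then every equivariant local sampler of the free Gibbs measure has $\mathbb E|R(v)|=\infty$.*

This extends the obstruction at criticality found on $\mathbb Z^d$ by van den Berg and Steif (1999). On Cayley graphs, Theorems 1 and 3 identify $\beta_c$ as the exact threshold for local sampling of the free state at finite expected cost.

## 3. Local Sampling under General Ising Models

Let $\mathcal M=\mathcal M(\Delta,b,\bar\chi)$ be the class of models in which every site has at most $\Delta$ neighbors and
$$
\sum_jQ_{ij}+|\mu_i|\le b\quad\text{for all }i,\qquad \chi(Q)\le\bar\chi .
$$
By Griffiths' inequality, $\mathcal M$ is closed under conditioning on the values of a set of spins. From now on $c$ and $C$ are positive constants that depend only on $(\Delta,b,\bar\chi)$ and may change from line to line.

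### 3.1. Backward histories

In Glauber dynamics, each site is updated at the times of a rate one Poisson process, and each update carries an independent mark $U$, uniform on $[0,1]$. An update of $i$ in state $x$ sets $x_i=+1$ if $U\le p_i(x)$, and $x_i=-1$ otherwise, where
$$
p_i(x)=\frac12\Big[1+\tanh\Big(\sum_jQ_{ij}x_j+\mu_i\Big)\Big].
$$
Let $X^+$ and $X^-$ use the same updates and start from all plus and all minus. Every other trajectory lies between them. Hence, at time $t$, the spins outside
$$
D_t=\{i:X_t^+(i)\ne X_t^-(i)\}
$$
do not depend on the initial state.

Fix a site $v$ and a time $T$. Put $H_T=\{v\}\cap D_T$ and move backward in time. Whenever a site $j$ in the current set is updated, say at time $t$, remove $j$ and add its neighbors in $D_{t-}$. This defines sets $H_t\subset D_t$. We call $S_T(v)=H_0$ the *support* of $v$. By construction, $X_T(v)$ is determined by the updates and the initial spins in $S_T(v)$. This is a version of the update support of Lubetzky and Sly (2013, 2017).

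**Theorem 4.** *There are $c,T_0>0$, depending only on $(\Delta,b,\bar\chi)$, such that every finite model in $\mathcal M$ satisfies*
$$
\max_v\mathbb E|S_T(v)|\le e^{-cT}\qquad\text{for all }T\ge T_0 .
$$

Showing that $S_T(v)$ is usually empty is not enough. It is nonempty with probability at least $e^{-T}$, and a priori it may then fill a ball of volume $e^{CT}$. The main work is to show that its size is $e^{o(T)}$ with overwhelming probability.

### 3.2. The sampler

Theorem 4 allows coupling from the past (Propp and Wilson, 1996) to be evaluated lazily. We charge unit cost for a neighbor query, a memory access, an operation on real numbers and a uniform random variable.

**Theorem 5.** *Every model in $\mathcal M$, finite or infinite, has a unique Gibbs measure and a local sampler for it. For each finite $\Lambda\subset V$, the time $N(\Lambda)$ needed to compute $(Y_v)_{v\in\Lambda}$ satisfies*
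$$
\mathbb E\,e^{cN(\Lambda)}\le e^{C|\Lambda|}.
$$
*The sampler commutes with all permutations of $V$ that preserve $(Q,\mu)$.*

Taking $\Lambda=V$ gives an exact sample of a finite model in expected time $O(n)$. Here are three families to which the theorem applies.

**Tree uniqueness.** Suppose that $Q_{ij}\le\beta$ and $(\Delta-1)\tanh\beta<1$. Bounding correlations by sums over self-avoiding walks (Fisher, 1967) gives
$$
\chi(Q)\le1+\frac{\Delta\tanh\beta}{1-(\Delta-1)\tanh\beta}.
$$
So Theorem 5 holds on all graphs of maximum degree $\Delta$, with arbitrary bounded fields and arbitrary pinnings. Theorem 3, applied to the $\Delta$-regular tree, shows that this range is optimal.

**Subgraphs of a transitive graph.** If $\beta<\beta_c(G)$, the theorem applies uniformly to all subgraphs of $G$, with any boundary condition. This range can extend beyond tree uniqueness.

**Bipartite antiferromagnets.** Reversing the spins on one side of the graph reduces these models to ferromagnets with fields of mixed sign, which are allowed in $\mathcal M$.

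## 4. Discussions

We have shown that the cost of sampling a ferromagnet locally is governed by its susceptibility and not by the growth of its graph. The result has three limitations. The proof relies on monotonicity, so it does not cover frustrated models. The constants are very large, and we make no claim about their behavior as $\bar\chi\to\infty$. Finally, we bound the number of inspected labels, and not the volume of the smallest ball that contains them.

## 5. Proof of Main Results

We prove the general Theorems 4 and 5 first, and then specialize to transitive graphs.

### 5.1. Preliminaries

Fix a finite model in $\mathcal M$. Write $\pi=\mathbb P_{Q,\mu}$, $\pi_u=\mathbb P_{Q,\mu+u\mathbf 1}$ and $M(x)=\sum_ix_i$. Let $x^{i\pm}$ be $x$ with its $i$th spin set to $\pm1$, and put $\partial_ig(x)=g(x^{i+})-g(x^{i-})$. Note that $\kappa\le p_i\le1-\kappa$, where $\kappa=(1+e^{2b})^{-1}$.

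The semigroup $P_t$ of the dynamics is reversible for $\pi$ and preserves increasing functions. Its generator is
$$
\mathcal Lg=-\sum_i\big(\mathbb 1\{x_i=+1\}-p_i(x)\big)\,\partial_ig. \tag{2}
$$
Thus $\mathcal Lg$ is a weighted sum of spins centered by their conditional means.

Besides the FKG and Griffiths inequalities, we use two published results.

**(A)** (Ding, Song and Sun, 2023, Corollary 1.3.) For every ferromagnetic $Q$ and every $\mu\in\mathbb R^V$,
$$
0\le\operatorname{Cov}_{Q,\mu}(X_i,X_j)\le\mathbb E_{Q,0}(X_iX_j).
$$

**(B)** (Bauerschmidt and Dagallier, 2024, Theorem 1.1.) A ferromagnetic model satisfies a log-Sobolev inequality for the form $\sum_i\pi[(\partial_if)^2]$, with a constant depending only on upper bounds for the spectral radius of $Q$ and for $\chi(Q)$. Since $p_i\in[\kappa,1-\kappa]$, the theorem of Gross (1975) then gives
$$
\|P_tf\|_{L^q(\pi)}\le\|f\|_{L^p(\pi)}\qquad\text{if }\ 0<q-1\le e^{ct}(p-1).
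$$

A *chain* of length $k$ is a sequence of $k$ updates at increasing times, with consecutive updates at equal or neighboring sites. In a time interval of length $\tau$,
$$
\mathbb P(\text{a chain of length }k\text{ ends at }v)\le\frac{((\Delta+1)\tau)^k}{k!}. \tag{3}
$$
If there is no such chain, the final spin at $v$ depends only on the initial spins and the updates in the ball $B(v,k)$. This ball has at most $(\Delta+1)^k$ sites.

Finally, define the *influence*
$$
\phi^t_{ij}(z)=\tfrac12\,\partial_iP_tx_j(z)\in[0,1].
$$
It is the probability that the trajectories started from $z^{i-}$ and $z^{i+}$ differ at $j$ at time $t$.

### 5.2. Proof of Theorem 4

The proof is divided into five steps.

#### 5.2.1. Conditional mean centering

The first lemma says that raising the field amounts to flipping spins upward at bounded rates.

**Lemma 1.** *Let $A=2e^{2b\bar\chi}$. There are functions $r_i^u(x)\in[0,A]$, continuous in $u\in\mathbb R$ and zero when $x_i=+1$, such that for every $g$,*
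$$
\frac{d}{du}\pi_u(g)=\operatorname{Cov}_{\pi_u}(g,M)=\sum_i\pi_u\big(r_i^u\,\partial_ig\big).
$$

The proof is in the Appendix. Combined with centering, the lemma gives the following estimates. A similar bilinear inequality is used for the random-cluster model by Feng, Guo and Zhang (2026).

**Lemma 2.** *For $t\ge1$ the following hold.*

*(a) $\mathbb P(v\in D_t)\le Ce^{-ct}$ for every $v$.*

*(b) If an event $\mathcal A$ depends only on the spins in $B\subset V$, then for every $u\in\mathbb R$,*
$$
\pi_uP_t(\mathcal A)\le\exp\big(C|B|e^{-ct}\big)\,\pi(\mathcal A).
$$

*(c) All row and column sums of the matrix $(\pi(\phi^t_{ij}))_{i,j}$ are at most $Ce^{-ct}$.*

*Proof.* Write $\preceq$ for stochastic domination. A site is minus at time $1$ if its last update in $[0,1]$ exists and has mark above $1-\kappa$. These events are independent, and each has probability $\kappa'=\kappa(1-e^{-1})$. Choose a constant $\theta_0$ so large that every one-site conditional probability of plus under $\pi_{\theta_0}$ is at least $1-\kappa'$. Then $X_1^+\preceq\pi_{\theta_0}$.

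Let $g$ be increasing and $0\le\theta\le\theta_0$. Under $\pi_\theta$, the conditional mean of $\mathbb 1\{x_i=+1\}$ given the other spins is a function $p_i^\theta\ge p_i+c\theta$. Since $\partial_ig\ge0$ does not depend on $x_i$, identity (2) and Lemma 1 give
$$
\pi_\theta(\mathcal Lg)=-\sum_i\pi_\theta\big[(p_i^\theta-p_i)\,\partial_ig\big]\le-\gamma\theta\operatorname{Cov}_{\pi_\theta}(g,M), \tag{4}
$$
where $\gamma=c/A$. Put $\theta(s)=\theta_0e^{-\gamma(s-1)}$. Applying (4) to $P_{t-s}g$ shows that $s\mapsto\pi_{\theta(s)}(P_{t-s}g)$ is nondecreasing on $[1,t]$. Together with the symmetric argument for $X^-$, this gives
$$
\pi_{-\theta(t)}\preceq X_t^-\preceq X_t^+\preceq\pi_{\theta(t)}. \tag{5}
$$
By (A), the derivative of $\pi_u(x_v)$ in $u$ is at most $\bar\chi$. Part (a) follows.

For (b), assume by symmetry that $u\ge0$. The likelihood ratio of $\pi_uP_t$ to $\pi$ is proportional to $P_te^{uM}$, which is increasing. The likelihood ratio of the marginals on $B$ is its conditional expectation given $x_B$, which is also increasing. That ratio is therefore largest on the event $B^+=\{x_B\equiv+1\}$. By (5), its value there is at most $\pi_{\theta(t)}(B^+)/\pi(B^+)$. For $0\le\theta\le\theta_0$, Lemma 1 gives
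$$
\frac{d}{d\theta}\log\pi_\theta(B^+)\le A\sum_{i\in B}\frac{\pi_\theta(x_{B\setminus\{i\}}\equiv+1)}{\pi_\theta(B^+)}\le C|B|.
$$
Integrating proves (b).

For (c), let $g$ be increasing. By (2) and Lemma 1,
$$
\frac d{dt}\operatorname{Cov}_\pi(P_tg,M)=-2\sum_i\pi\big[p_i(1-p_i)\,\partial_iP_tg\big]\le-c\operatorname{Cov}_\pi(P_tg,M).
$$
Hence $\operatorname{Cov}_\pi(P_tx_j,M)\le\bar\chi e^{-ct}$. Conditioning on all spins but the $i$th and using FKG, we get
$$
\operatorname{Cov}_\pi(P_tx_j,x_i)\ge2\pi\big[p_i(1-p_i)\,\partial_iP_tx_j\big]\ge c\,\pi(\phi_{ij}^t).
$$
The left side is symmetric in $i$ and $j$ by reversibility. Summing over either index proves (c). ∎

#### 5.2.2. Reduction and choice of scales

Let $\rho$ be the length of the longest chain in $[0,T]$ that ends at $v$. Then $|S_T(v)|\le(\Delta+1)^\rho$, and (3) gives
$$
\mathbb E\big[(\Delta+1)^\rho;\ \rho\ge k_0\big]\le\sum_{k\ge k_0}\frac{((\Delta+1)^2T)^k}{k!}. \tag{6}
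$$
For $k_0=\lceil e^2(\Delta+1)^2T\rceil$ and $T\ge1$, the right side is at most $e^{-T}$. On $\{\rho<k_0\}$, the support is unchanged if we pin all spins outside $B(v,k_0)$. The pinned model is in $\mathcal M$. We may therefore assume that
$$
n\le e^{CT}.
$$

In the rest of this proof $T\to\infty$, and all estimates are uniform over such models. A quantity is *negligible* if it is $O(e^{-KT})$ for every fixed $K$. Multiplication by $e^{O(T)}$ preserves this property.

Put $\omega_0=\sqrt T$, $\omega_{k+1}=\sqrt{\log\omega_k}$ and $\ell_k=\lceil T/\omega_k\rceil$. Then
$$
\ell_0\ll\ell_1\ll\dots\ll\ell_7\ll T,\qquad \ell_{k+1}\log(\ell_{k+1}/\ell_k)\gg T .
$$
By (3) and a union bound over sites, for any given interval of length $O(\ell_k)$,
$$
\mathbb P(\text{the interval contains a chain of length }\ell_{k+1})\ \text{ is negligible.} \tag{7}
$$
We write $L=\ell_2$.

#### 5.2.3. A path of typical configurations

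We will bound the growth of $D_t$ by adding influences along a path from $X_t^-$ to $X_t^+$. Influences may be large at atypical configurations, so the path must be chosen with care.

A *particle* is a pair $(z,i)$ with $z_i=-1$. It stands for the step from $z$ to $z^{i+}$. Apply an update of site $j$, with mark $U$, to both ends of the step. There are three cases.

- If $j=i$, the two ends merge and the particle dies.
- If $j\ne i$ and $p_j(z)<U\le p_j(z^{i+})$, the ends now differ at two sites. We replace the particle by $(z^{j-},j)$ and $(z^{j+},i)$.
- Otherwise the particle becomes $(z',i)$, where $z'$ is the updated $z$.

If some particles form an increasing path between two configurations, their descendants form an increasing path between the updated configurations. In particular, $\phi^t_{ij}(z)$ is the expected number of descendants of $(z^{i-},i)$ at site $j$ at time $t$.

**Lemma 3.** *Start from one particle $(z,i)$, and let $X$ be the Glauber dynamics started from $z$. There are nonnegative random weights $w_t(l)$, $l\in V$, such that for every function $F$,*
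$$
\mathbb E\sum_{(z',l)\text{ alive at time }t}F(z',l)=\mathbb E\sum_lw_t(l)\,F(X_t,l).
$$
*Moreover, $|w_t|=\sum_lw_t(l)$ satisfies $\mathbb E|w_t|^q\le\exp(C^qt)$ for every integer $q\ge1$.*

**Lemma 4.** *For large $T$, there is a nonnegative matrix $W$, with all row and column sums at most $e^{-cL}$, such that the set*
$$
\mathcal B=\{z:\phi^L_{ij}(z)>W_{ij}\text{ for some }i,j\}
$$
*has negligible probability under $\pi_uP_t$, uniformly in $u\in\mathbb R$ and $t\ge\ell_4$.*

Both lemmas are proved in the Appendix.

Let $(Z^u)_{|u|\le T^2}$ be independent of the updates. It starts with law $\pi_{-T^2}$ and, as $u$ increases, flips site $i$ from minus to plus at rate $r_i^u$. The identity in Lemma 1 is the forward equation of this process, so $Z^u\sim\pi_u$ for every $u$. Except with negligible probability, it starts at all minus and ends at all plus.

Take its jumps as the initial particles. On the event just described, the particles alive at time $t$ form an increasing path from $X_t^-$ to $X_t^+$. There is then exactly one particle at each site of $D_t$, and none elsewhere.

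Call a particle $(z,i)$ *bad* if $z\in\mathcal B$. By Lemma 3 and the Cauchy–Schwarz inequality, the expected number of bad particles at a time $t\in[\ell_4,T]$ is at most
$$
2T^2\cdot An\cdot e^{Ct}\,\sup_u\big(\pi_uP_t(\mathcal B)\big)^{1/2}.
$$
This is negligible by Lemma 4.

Let $\mathcal F_t$ be generated by $Z$ and the updates up to time $t$. If the path is complete and has no bad particle at time $t$, telescoping along it gives
$$
\mathbb P(j\in D_{t+L}\mid\mathcal F_t)=\sum_{(z,i)\text{ alive at time }t}\phi^L_{ij}(z)\le\sum_{i\in D_t}W_{ij}. \tag{8}
$$

#### 5.2.4. Local sparsity

Choose $t_0\in[\ell_4,\ell_4+L)$ so that $T-t_0$ is a multiple of $L$, and put $t_k=t_0+kL$. Let $\mathcal G_k$ be the event that

- the initial path runs from all minus to all plus;
- there is no bad particle at any of the times $t_0,\dots,t_{k-1}$;
- none of the intervals $[t_0,t_1],\dots,[t_{k-1},t_k]$ contains a chain of length $\ell_3$.

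For $t_k\le T$, the complement of $\mathcal G_k$ has negligible probability.

Color the sites with $m=e^{O(\ell_3)}$ colors, so that balls of radius $\ell_3$ around sites of the same color are disjoint. For a vector $a$, write $a(D)=\sum_{j\in D}a_j$. We claim that
$$
\mathbb E\big[e^{a(D_{t_k})};\ \mathcal G_k\big]\le\exp\big(\mathbf 1^\top(2W)^ka\big)\qquad\text{for all }a\in[0,1/m]^V. \tag{9}
$$

This is clear for $k=0$. For the inductive step, let $\xi_j$ indicate that $j\in D_{t_{k+1}}$ and that no chain of length $\ell_3$ in $[t_k,t_{k+1}]$ ends at $j$. Given $\mathcal F_{t_k}$, the variable $\xi_j$ depends only on the updates in $B(j,\ell_3)$. So variables of the same color are conditionally independent. Hölder's inequality over the colors, and $e^x\le1+2x$ on $[0,1]$, give
$$
\mathbb E\big[e^{\sum_ja_j\xi_j}\mid\mathcal F_{t_k}\big]
\le\prod_j\mathbb E\big[e^{ma_j\xi_j}\mid\mathcal F_{t_k}\big]^{1/m}
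\le\exp\Big(2\sum_ja_j\,\mathbb E[\xi_j\mid\mathcal F_{t_k}]\Big). \tag{10}
$$
On $\mathcal G_k$, if there is no bad particle at time $t_k$, then (8) bounds the right side by $\exp\{(2Wa)(D_{t_k})\}$. The vector $2Wa$ again lies in $[0,1/m]^V$. This proves (9).

Now take $a=\mathbb 1_{B(j,\ell_5)}/m$. If $kL\ge\ell_6$, the exponent in (9) is at most $e^{O(\ell_5)}(2e^{-cL})^k\le1$. Apply Markov's inequality and a union bound. Except with negligible probability,
$$
|D_{t_k}\cap B(j,\ell_5)|\le mT^2\qquad\text{for all }j\text{ and all }t_k\in[t_0+\ell_6,T]. \tag{11}
$$

#### 5.2.5. The size of the support

Let $\ell=L\lceil\ell_4/L\rceil$. Follow the history backward from time $T$ in steps of length $\ell$, for as long as the time stays at least $t_0+\ell_6$. By (7), except with negligible probability, each step satisfies
$$
H_{t-\ell}\subset\bigcup_{j\in H_t}\big(D_{t-\ell}\cap B(j,\ell_5)\big).
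$$
By (11), a step multiplies the size of the history by at most $mT^2=e^{O(\ell_3)}$. There are at most $T/\ell_4$ steps.

The remaining initial interval has length $O(\ell_6)$. By (7), it multiplies the size by at most $(\Delta+1)^{\ell_7}$. Hence, except with negligible probability,
$$
|S_T(v)|\le\exp\big\{O(\ell_3T/\ell_4)+O(\ell_7)\big\}=e^{o(T)}.
$$
The support is empty unless $v\in D_T$, and it always has at most $n\le e^{CT}$ sites. Lemma 2(a) now gives
$$
\mathbb E|S_T(v)|\le Ce^{-cT+o(T)}+\text{a negligible term}.
$$
Adding the error $e^{-T}$ from Section 5.2.2 completes the proof. ∎

### 5.3. Proof of Theorem 5

**One block.** Fix $T\ge T_0$ with $e^{-cT}\le1/8$ in Theorem 4. Fix $r$ so large that the right side of (6), with $k_0=r$, is at most $1/8$.

In a block of time of length $T$, define the *depth* of an update as the length of the longest chain that ends with it. Discard all updates of depth greater than $r$. Let $\Phi$ be the resulting random map on configurations, and define the support $\tilde S(v)$ as before, using only the retained updates.

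Updates of equal depth occur at distinct, nonadjacent sites, and $\Phi$ is obtained by performing them in order of depth. Depths do not depend on the marks. Hence, given the update times, $\Phi$ consists of $r$ rounds of resampling an independent set from its conditional law. It therefore preserves every Gibbs measure, also when $V$ is infinite.

We have $\tilde S(v)\subset B(v,r)$. This set, and the rule that computes $\Phi(x)_v$ from the spins on it, depend only on the first $r+1$ updates at each site of $B(v,2r)$. Both can be found in constant time.

Pin the spins outside $B(v,2r+1)$, which does not affect $\tilde S(v)$. In this finite model, $\tilde S(v)=S_T(v)$ if $\rho\le r$, and $|\tilde S(v)|\le(\Delta+1)^\rho$ otherwise. Theorem 4 and (6) give
$$
\mathbb E|\tilde S(v)|\le1/4 .
$$

**The algorithm.** The label of a site is an infinite sequence of independent blocks of updates. These define i.i.d. maps $\Phi_0,\Phi_1,\dots$, with supports $\tilde S_0,\tilde S_1,\dots$. Given $\Lambda$, put
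$$
\Lambda_0=\Lambda,\qquad \Lambda_{k+1}=\bigcup_{v\in\Lambda_k}\tilde S_k(v),
$$
and stop at the first $k$ with $\Lambda_k=\emptyset$. The restriction of $\Phi_0\circ\dots\circ\Phi_{k-1}(x)$ to $\Lambda$ then does not depend on $x$. The algorithm outputs this restriction, which it evaluates in time $O(\sum_j|\Lambda_j|)$.

**Cost.** Color the sites with a constant number $m'$ of colors, so that balls of radius $2r$ around sites of the same color are disjoint. Put $a=1/(m'(\Delta+1)^r)$. The argument for (10) gives
$$
\mathbb E\big[e^{a|\Lambda_{k+1}|}\mid\Lambda_0,\dots,\Lambda_k\big]\le\exp\Big(2a\sum_{v\in\Lambda_k}\mathbb E|\tilde S(v)|\Big)\le e^{a|\Lambda_k|/2}.
$$
So $\exp\{a|\Lambda_k|+\frac a2\sum_{j<k}|\Lambda_j|\}$ is a supermartingale. By monotone convergence,
$$
\mathbb E\exp\Big(\frac a2\sum_j|\Lambda_j|\Big)\le e^{a|\Lambda|}.
$$
This proves the bound on $N(\Lambda)$, and shows that the algorithm halts.

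**Correctness.** For every $x$, the output at $v$ equals $Y_v=\lim_k(\Phi_0\circ\dots\circ\Phi_k(x))_v$. It therefore does not depend on $\Lambda$. Draw $x$ from any Gibbs measure, independently of the labels. Each composition then has that law, and so does $Y$. This also proves uniqueness. The construction uses no ordering of the sites, so it has the stated symmetry. ∎

### 5.4. Proof of Theorems 1 and 2

For $\beta<\beta_c$ the model belongs to some class $\mathcal M$, so Theorem 1 follows from Theorem 5.

For Theorem 2, fix $(\beta_0,h_0)$ with $0<\beta_0<\beta_c$, and keep the corresponding $T$ and $r$. Let $d$ be the degree of $G$. The thresholds
$$
\tfrac12\big[1+\tanh(\beta k+h)\big],\qquad k=-d,-d+2,\dots,d,
$$
divide $[0,1]$ into $d+2$ cells. Their lengths $\lambda_s(\beta,h)$ are positive and analytic.

The algorithm uses a mark only through the index $s$ of its cell, and otherwise does not depend on $(\beta,h)$. The quantity $\mathbb E|\tilde S(v)|$ is continuous in the cell lengths, so it stays below $1$ near $(\beta_0,h_0)$. The algorithm therefore halts and is exact for these parameters too. Running it on the sites on which $f$ depends, and changing measure, we get
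$$
\mathbb E_{\beta,h}f=\mathbb E_{\beta_0,h_0}\Big[f(Y)\prod_{\text{inspected marks}}\frac{\lambda_s(\beta,h)}{\lambda_s(\beta_0,h_0)}\Big].
$$
In a small complex neighborhood of $(\beta_0,h_0)$, each factor is holomorphic and has modulus at most $1+\epsilon$. The number of factors has a finite exponential moment. For $\epsilon$ small, the right side is holomorphic by dominated convergence. ∎

### 5.5. Proof of Theorem 3

We use a standard coupling of decision trees. Suppose that $\mathbb E|R(v)|=K<\infty$. Let $\eta$ and $\eta'$ be independent label fields, and fix sites $o$ and $v$. Let $\eta''$ equal $\eta$ on $R(o;\eta)$ and $\eta'$ elsewhere.

Since $R(o;\eta)$ is revealed adaptively, $\eta''$ is again i.i.d., and $Y_o(\eta'')=Y_o(\eta)$. If $R(o;\eta)$ and $R(v;\eta')$ are disjoint, then also $Y_v(\eta'')=Y_v(\eta')$. Spins have mean zero in the free state, so
$$
\mathbb E(Y_oY_v)\le2\sum_j\mathbb P(j\in R(o))\,\mathbb P(j\in R(v)).
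$$
On a Cayley graph, $\mathbb P(j\in R(v))$ depends only on $v^{-1}j$, and so its sum over $v$ is $K$. Thus $\chi(Q)\le2K^2$, which forces $\beta<\beta_c$. ∎

## Appendix – Proof of Auxiliary Results

**Proof of Lemma 1.** We run the Gaussian transform in continuous time. This is stochastic localization (Eldan, 2013). Its combination with (A) follows Bauerschmidt and Dagallier (2024).

The matrix $\Gamma=Q+bI$ is positive semidefinite, with nonnegative entries and row sums at most $2b$. Let $Y\sim\pi_u$, and observe
$$
\zeta_s=s\Gamma^{1/2}Y+B_s,\qquad 0\le s\le1,
$$
where $B$ is an independent standard Brownian motion in $\mathbb R^V$. The conditional law of $Y$ at time $s$ is proportional to
$$
\pi_u(y)\exp\Big(\zeta_s^\top\Gamma^{1/2}y-\frac s2\,y^\top\Gamma y\Big).
$$
This is an Ising model with couplings $(1-s)Q$. Write $\mathbb E_s$ and $\operatorname{Cov}_s$ for its moments, and $\Sigma_s$ for its covariance matrix. By (A) and Griffiths' inequality, $\Sigma_s$ has nonnegative entries and row sums at most $\bar\chi$.

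The filtering equation is $d\,\mathbb E_sg=\operatorname{Cov}_s(g,Y)^\top\Gamma^{1/2}d\tilde B_s$, where $\tilde B$ is the innovation Brownian motion. By Itô's formula, the vector $\operatorname{Cov}_s(g,Y)$ has drift $-\Sigma_s\Gamma\operatorname{Cov}_s(g,Y)$.

Let $\alpha_s$ solve $\dot\alpha_s=\Gamma\Sigma_s\alpha_s$ with $\alpha_0=\mathbf 1$. Its entries lie in $[1,e^{2b\bar\chi}]$. The process $\alpha_s^\top\operatorname{Cov}_s(g,Y)$ is bounded and has no drift, so it is a martingale.

At time $1$ the conditional law is a product measure. If $q_i$ denotes its probability of plus at $i$, then
$$
\operatorname{Cov}_1(g,Y_i)=2q_i\,\mathbb E_1\big[\mathbb 1\{Y_i=-1\}\,\partial_ig(Y)\big].
$$
Consequently,
$$
\operatorname{Cov}_{\pi_u}(g,M)=\sum_i\mathbb E\big[2\alpha_1(i)\,q_i\,\mathbb 1\{Y_i=-1\}\,\partial_ig(Y)\big].
$$
Take $r_i^u(x)=2\cdot\mathbb 1\{x_i=-1\}\,\mathbb E[\alpha_1(i)q_i\mid Y=x]$. Given $Y=x$ and $B$, the integrand is bounded and continuous in $u$. Hence $r_i^u(x)$ is continuous in $u$. ∎

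**Proof of Lemma 3.** Let $w_0$ be the indicator of $i$. Suppose that $X$ is in state $x$ when site $j$ is updated. Write $p=p_j(x)$, and $p^l=p_j(x^{l+})$ for $l\ne j$. Then $p^l=p$ unless $l\sim j$. If the outcome is plus, set
$$
w(l)\leftarrow w(l)\frac{p^l}{p}\quad(l\ne j),\qquad w(j)\leftarrow0.
$$
If the outcome is minus, set
$$
w(l)\leftarrow w(l)\frac{1-p^l}{1-p}\quad(l\ne j),\qquad w(j)\leftarrow\sum_{l\sim j}w(l)\frac{p^l-p}{1-p}.
$$
The right sides use the weights before the update.

At this update, a particle at $j$ dies. A particle $(x,l)$ with $l\ne j$ has offspring $(x^{j+},l)$, $(x^{j-},l)$ and $(x^{j-},j)$ with probabilities $p^l$, $1-p^l$ and $p^l-p$, respectively. The rules above reproduce exactly these expected numbers. Both sides of the asserted identity thus solve the same finite linear system of forward equations, with the same initial condition.

An update of $j$ increases $|w|$ by at most $\kappa^{-1}\sigma_j$, where $\sigma_j=\sum_{l\sim j}w(l)$. We have $\sigma_j\le|w|$ and $\sum_j\sigma_j\le\Delta|w|$. The drift of $|w|^q$ is therefore at most
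$$
\sum_j\big[(|w|+\kappa^{-1}\sigma_j)^q-|w|^q\big]\le q\Delta\kappa^{-1}(1+\kappa^{-1})^{q-1}|w|^q\le C^q|w|^q.
$$
Gronwall's inequality gives the moment bound. ∎

**Proof of Lemma 4.** Put $s=\ell_0$ and $\varepsilon=e^{-T^2}$.

*Step 1: smoothing.* Let $0\le F\le1$, and let $\delta=e^{-cs/2}$ with $c$ as in (B). Since $\delta T^2\to0$, we have $\varepsilon^{-\delta}\le2$ for large $T$. Hence
$$
\|P_sF\|_{L^{1+1/\delta}(\pi)}\le\|F\|_{L^{1+\delta}(\pi)}\le\pi(F)^{1/(1+\delta)}\le2(\pi(F)+\varepsilon).
$$
By Markov's inequality,
$$
\pi\big\{P_sF>4(\pi(F)+\varepsilon)\big\}\le2^{-1/\delta}, \tag{12}
$$
which is negligible.

*Step 2: influences under $\pi$.* Write $F_{lj}=\phi^{L-s}_{lj}$. Split the life of the particle $(z^{i-},i)$ at time $s$. By (7), its descendants outside $B(i,\ell_1)$ contribute a negligible amount. Lemma 3 gives, uniformly in $z$,
$$
\phi^L_{ij}(z)\le\sum_{l\in B(i,\ell_1)}\mathbb E\big[w_s(l)F_{lj}(X_s)\big]+\text{a negligible term},
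$$
where $X_0=z^{i-}$.

Choose an integer $q$ of order $\log T$ with $C^q\le\sqrt T$ in Lemma 3. Then
$$
\mathbb E\big[|w_s|;\ |w_s|>e^{\ell_1}\big]\le\exp\{O(T)-(q-1)\ell_1\}.
$$
This is negligible, because $\ell_1$ has order $T/\sqrt{\log T}$. Therefore
$$
\phi^L_{ij}(z)\le e^{\ell_1}\sum_{l\in B(i,\ell_1)}P_sF_{lj}(z^{i-})+\text{a negligible term}.
$$
Changing one spin changes $\pi$ by a bounded factor. By (12) and a union bound, there is a negligible $\varepsilon_1$ such that, outside a set of negligible $\pi$-probability,
$$
\phi^L_{ij}(z)\le W'_{ij}:=4e^{\ell_1}\sum_{l\in B(i,\ell_1)}\pi(F_{lj})+\varepsilon_1\qquad\text{for all }i,j. \tag{13}
$$

*Step 3: transfer to $\pi_uP_t$.* By (7), changing $z$ outside $B(j,\ell_3)$ changes $\phi^L_{ij}(z)$ by at most a negligible amount $\varepsilon_2$. Put $W_{ij}=W'_{ij}+\varepsilon_2$. By Lemma 2(c), the row and column sums of $W$ are at most
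$$
e^{O(\ell_1)}e^{-c(L-s)}+n(\varepsilon_1+\varepsilon_2).
$$
Since $\ell_1\ll L\ll T$, this is at most $e^{-cL}$ after decreasing $c$.

Let $\mathcal A_{ij}$ be the set of configurations that agree on $B(j,\ell_3)$ with some $z$ for which $\phi_{ij}^L(z)>W_{ij}$. Every element of $\mathcal A_{ij}$ violates (13), so $\pi(\mathcal A_{ij})$ is negligible.

The event $\mathcal A_{ij}$ depends on $e^{O(\ell_3)}$ spins, and $\ell_3\ll\ell_4$. For large $T$, Lemma 2(b) therefore gives $\pi_uP_t(\mathcal A_{ij})\le2\pi(\mathcal A_{ij})$ for all $u$ and all $t\ge\ell_4$. Since $\mathcal B\subset\bigcup_{i,j}\mathcal A_{ij}$, the lemma follows. ∎
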